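\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsfonts,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{On the entropy of quantum limits on manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a noncompact hyperbolic manifold of finite volume. The microlocal lifts of high energy eigenfunctions of $M$ accumulate on measures $\mu$ that are invariant under the geodesic flow. Their mass may be less than one because of the cusps. We prove that whenever $\mu\neq 0$, its normalization has at least half of the maximal entropy, however much mass has escaped. For compact $M$ this is a theorem of Anantharaman and Nonnenmacher. We make no arithmetic assumption. The result holds on all locally symmetric spaces of rank one and finite volume, and it applies to logarithmic quasimodes and to Eisenstein series of large norm. In particular, closed geodesics carry at most half of the mass that does not escape.
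\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space of real dimension $n$, scaled so that its largest sectional curvature is $-1$. Let $G$ be the identity component of its isometry group. By a {\it cusped manifold} we mean a noncompact quotient $M=\Gamma\backslash X$ of finite volume, where $\Gamma\subset G$ is discrete and torsion-free. We write $2\rho$ for the exponential growth rate of the volume of balls in $X$, so that $2\rho=n-1$ in the real case. The Laplace operator $\Delta$ is taken to be nonnegative. Its continuous spectrum on $M$ is $[\rho^2,\infty)$, and the eigenfunctions with eigenvalue above $\rho^2$ are the {\it cusp forms}.

We identify tangent and cotangent vectors and denote the unit tangent bundle by $SM$.

\begin{defn}\label{def}
A {\it sequence of quasimodes} is a sequence $(t_j,u_j)$ with $t_j\to\infty$, with $u_j$ of norm one in $L^2(M)$ and in the domain of $\Delta$, and with
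$$\norm{(\Delta-\rho^2-t_j^2)u_j}=o\Big(\frac{t_j}{\log t_j}\Big).$$
A measure $\mu$ is a {\it quantum limit} if, for some such sequence,
$$\langle \operatorname{Op}_{1/t_j}(a)u_j,u_j\rangle\longrightarrow\int a\,d\mu\qquad\text{for all } a\in C_c^\infty(T^*M).$$
Here $\operatorname{Op}$ is a semiclassical quantization.
\end{defn}

Normalized cusp forms with eigenvalues tending to infinity are the main example. Every sequence of quasimodes has a subsequence with a quantum limit. This limit is carried by $SM$ and is invariant under the geodesic flow \cite[Chapter 5]{Zw}. Its total mass $|\mu|$ is at most one, and $1-|\mu|$ is the mass that escapes into the cusps.

For a finite invariant measure $\nu\neq0$ we put
$$h(\nu)=|\nu|\,h_{KS}(\nu/|\nu|),$$
where $h_{KS}$ is the Kolmogorov--Sinai entropy of the time one map, and we put $h(0)=0$. Then $h$ is additive and homogeneous, and $0\le h(\nu)\le 2\rho|\nu|$. The upper value is taken by the Liouville measure, and the lower one by measures on closed geodesics.

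Rudnick and Sarnak \cite{R-S} conjectured that eigenfunctions equidistribute in negative curvature. On compact manifolds, Anantharaman \cite{A1} showed that their limits have positive entropy. This was sharpened as follows.

\begin{prop}\textbf{(Anantharaman--Nonnenmacher \cite{A-N})}\label{AN}
On a compact real hyperbolic manifold, every quantum limit of eigenfunctions satisfies $h_{KS}(\mu)\ge\rho$.
\end{prop}

There are related bounds for compact surfaces of variable curvature \cite{R} and for compact locally symmetric spaces \cite{A-S}. On compact hyperbolic surfaces the limits also have full support \cite{D-J}. In the presence of cusps, Zelditch \cite{Ze} proved equidistribution on average over the spectrum of a surface. For individual sequences the main result uses Hecke operators.

\begin{prop}\textbf{(Lindenstrauss \cite{L}, Soundararajan \cite{So})}
The only quantum limit of Hecke--Maass cusp forms on the modular surface is the normalized Liouville measure.
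\end{prop}

As far as we know, no entropy bound has been proved on any cusped manifold without Hecke operators. This leaves the following problem.

\textbf{Question.} {\it Does Proposition \ref{AN} hold for cusped manifolds?}

There are two obstacles. The proof in \cite{A-N} uses a finite partition of the manifold into sets smaller than the injectivity radius, and a cusped manifold has no such partition. Moreover, entropy can escape into the cusps together with mass. Our main result answers the question for every nonzero limit.

\begin{thm}\label{main}
Every quantum limit $\mu$ on a cusped manifold satisfies
$$h(\mu)\ge\rho\,|\mu|.$$
That is, either $\mu=0$ or $\mu/|\mu|$ has at least half of the maximal entropy.
\end{thm}

The theorem extends to orbifolds of finite volume by passing to a finite torsion-free cover, since finite-to-one factor maps preserve entropy. So it applies to Hecke triangle groups, to noncongruence subgroups of the modular group, and to arbitrary bases of cusp forms on the modular surface.

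We do not prove that $\mu\ne0$. For quasimodes this can fail: in a cusp of a surface, take $y^{1/2+it}\theta(t^{-1}\log y)$ with $\theta\in C_c^\infty(1,2)$ and normalize it. Hence the factor $|\mu|$ cannot be removed from Theorem \ref{main}.

Since $h(\nu)\le 2\rho|\nu|$ for all invariant $\nu$, we obtain at once:

\begin{cor}
Let $\mu=\mu_0+\mu_1$ be a quantum limit, where $\mu_0$ and $\mu_1$ are invariant measures and $h(\mu_0)=0$. Then $|\mu_0|\le\frac12|\mu|$. In particular, the union of all closed geodesics has $\mu$-measure at most $\frac12|\mu|$.
\end{cor}

Phillips and Sarnak \cite{P-S} gave evidence that a typical cusped surface has few cusp forms, so the continuous spectrum is also of interest. Let $M$ be a surface, with disjoint cusps $\{y>1\}/\langle z\mapsto z+1\rangle$. Let $E_t$ be the Eisenstein series attached to one of the cusps, at $s=\frac12+it$. Let $E_t^\flat\in L^2(M)$ be obtained from $E_t$ by subtracting its constant term in each region $y>1$.

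\begin{cor}\label{eis}
Suppose that $t_j\to\infty$ and $\norm{E^\flat_{t_j}}^2/\log t_j\to\infty$. Then every limit $\mu$ of the microlocal lifts of $E_{t_j}/\norm{E^\flat_{t_j}}$ satisfies $h(\mu)\ge\frac12|\mu|$.
\end{cor}

By the Maass--Selberg relations and Selberg's form of Weyl's law \cite[Chapters 6 and 11]{I}, such a sequence exists whenever the cusp forms alone do not satisfy Weyl's law.

The deduction of Corollary \ref{eis} takes only a few lines. Put $r=\log y$. In each cusp the constant term of $E_t$ is $y^{1/2}v(r)$ with $v=\alpha e^{itr}+\beta e^{-itr}$, and $|\alpha|,|\beta|\le1$ because the scattering matrix is unitary. On functions of the form $y^{1/2}v(r)$, the norm is that of $v$ in $L^2(dr)$, and $\Delta-\frac14$ acts as $-\partial_r^2$. Choose a smooth function $\theta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $w_t$ be $E_t$ with each $v(r)$ replaced by $\theta(r/\log t)v(r)$. Then
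$$\norm{w_t}^2=\norm{E_t^\flat}^2+O(\log t),\qquad \norm{(\Delta-\tfrac14-t^2)w_t}=O\big(t/\sqrt{\log t}\big).$$
Thus $w_{t_j}/\norm{w_{t_j}}$ is a sequence of quasimodes, and $\norm{w_{t_j}}\sim\norm{E_{t_j}^\flat}$. On a given compact set $w_t=E_t$ for large $t$. Hence $\mu$ is a quantum limit and Theorem \ref{main} applies.

\subsection{A pressure inequality}
Let $C_0(SM)$ be the space of continuous real functions on $SM$ that vanish at infinity. For $f\in C_0(SM)$ define
$$P(f)=\sup_\nu\Big(h(\nu)+\int f\,d\nu\Big),\qquad Q(f)=\max\{P(f)-\rho,\,0\},$$
where $\nu$ ranges over the invariant probability measures. The number $P(f)$ is the {\it pressure} of $f$. We shall obtain Theorem \ref{main} from the following dual statement.

\begin{thm}\label{pressure}
Let $\mu$ be a quantum limit on a cusped manifold $M$. Then
$$\int f\,d\mu\le Q(f)\qquad\text{for all } f\in C_0(SM).$$
\end{thm}

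Here is an outline of the proof. We perturb the Schr\"odinger evolution by $zF$, where $F$ quantizes a compactly supported $f$ and $z$ is a complex parameter. The overlap of the perturbed and the unperturbed evolution of a quasimode at time $T$ is an entire function of $z$. It equals $1$ at the origin, and its derivative there is about $T\int f\,d\mu$. On the imaginary axis its modulus is at most about $1$. For $\re z=1$ it grows in $T$ at rate at most $Q(f)$. The maximum principle then bounds the derivative. Only waves that start and end in the support of $F$ enter the estimate for $\re z=1$. These can be followed in $X$, so we never need to describe the quasimode inside the cusps.

To pass to Theorem \ref{main} we use a theorem of Einsiedler, Kadyrov and Pohl \cite{E-K-P}: a unit of escaping mass takes with it entropy at most $\rho$. This is the same number as the threshold in Proposition \ref{AN}, which is why the bound does not deteriorate when mass escapes.

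Several ingredients are borrowed. Obtaining an entropy bound by differentiating an interpolation inequality at its endpoint is due to Hirschman \cite{Hi}. The same idea underlies the uncertainty principle of Maassen and Uffink \cite{M-U} that is used in \cite{A-N}. Bounds for propagators in terms of pressure are due to Nonnenmacher and Zworski \cite{N-Z} and, for damped waves on compact manifolds, to Schenck \cite{Sc}; see also \cite{A2}. Long time parametrices on the universal cover go back to B\'erard \cite{Be}.

In \S2 we collect the results that we quote and define the operators. In \S3 we estimate the perturbed evolution. Theorem \ref{pressure} is proved in \S4 and Theorem \ref{main} in \S5.

\section{Preliminaries}
We fix a cusped manifold $M=\Gamma\backslash X$ and a point $o\in X$. A function on $M$ or on $TM$ and its lift are denoted by the same letter.

\subsection{Entropy and pressure}
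Let $f$ be a smooth, compactly supported real function on $SM$. For $x,x'\in X$ we write $\int_x^{x'}f$ for the integral of $f$ along the oriented geodesic segment from $x$ to $x'$.

\begin{prop}\textbf{(Paulin--Pollicott--Schapira \cite[Lemma 3.2 and Theorem 6.1]{P-P-S})}\label{PPS}\\*
\textbf{(i)} If $x$ and $x'$ are moved by distances at most $R$, then $\int_x^{x'}f$ changes by at most a constant depending on $f$ and $R$.\\*
\textbf{(ii)} The series $\sum_{\gamma\in\Gamma}\exp\big(\int_o^{\gamma o}f-\sigma\, d(o,\gamma o)\big)$ converges for every $\sigma>P(f)$.
\end{prop}

Convergence of measures always means convergence against functions in $C_0(SM)$. The next result was first proved for the modular surface in \cite{E-L-M-V}.

\begin{prop}\textbf{(Einsiedler--Kadyrov--Pohl \cite{E-K-P})}\label{EKP}
If invariant probability measures $\nu_j$ on $SM$ converge to $\nu$, then
$$\limsup_j h(\nu_j)\le h(\nu)+\rho\,(1-|\nu|).$$
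\end{prop}

In \cite{E-K-P} this is stated on $\Gamma\backslash G$. That space is a compact group extension of $SM$. Lifting a measure by Haar measure on the fibers preserves mass, entropy and convergence, so the statement descends to $SM$.

\subsection{Plane waves}\label{plane}
For $\xi\in\partial X$ let $b_\xi$ be the Busemann function that vanishes at $o$ and decreases towards $\xi$. Its gradient $V=V_\xi$ is a unit vector field of divergence $2\rho$. The flow $\psi_s$ of $V$ moves points away from $\xi$ along geodesics, and $b_\xi\circ\psi_s=b_\xi+s$. The {\it plane wave}
$$e_{\lambda,\xi}=\exp\big((i\lambda-\rho)b_\xi\big)$$
satisfies $\Delta e_{\lambda,\xi}=(\rho^2+\lambda^2)e_{\lambda,\xi}$.

The Iwasawa group $NA$ fixing $\xi$ acts simply transitively on $X$. Identify it with $X$. Then $V$ is left-invariant, so all its covariant derivatives are bounded. The norms $\norm{\cdot}_{C^k}$ on $X$ can be computed, up to constants, in a left-invariant frame consisting of $V$ and of root vectors. The map $\psi_{-s}$ is a right translation, and for $s\ge0$ it multiplies each field of this frame by a constant in $(0,1]$. Therefore
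\begin{equation}\label{contract}
\norm{a\circ\psi_{-s}}_{C^k}\le C_k\norm{a}_{C^k}\qquad(s\ge0),
\end{equation}
with $C_k$ independent of $s$ and $\xi$.

Let $m$ be an even Schwartz function whose Fourier transform is supported in $[-1,1]$. By finite propagation speed, the operator $m(\sqrt{\Delta-\rho^2})$ commutes with lifting from $M$ to $X$, and its kernel on $X$ vanishes for $d(x,x')>1$. This kernel equals
\begin{equation}\label{kernel}
\int_0^\infty\int_{\partial X}m(\lambda)\,e_{\lambda,\xi}(x)\,\overline{e_{\lambda,\xi}(x')}\,p(\lambda)\,d\xi\,d\lambda .
\end{equation}
Here $d\xi$ is the visual probability measure at $o$, and the Plancherel density satisfies $0\le p(\lambda)\le C(1+\lambda)^{n-1}$. See \cite[Chapter IV, \S7]{He1} and \cite[Chapter III, \S1]{He2}.

\subsection{Observables}\label{obs}
Let $\kappa\in C_c^\infty(TM)$ satisfy $\kappa(x,-v)=\overline{\kappa(x,v)}$. For large $t$ define
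$$f(x,\eta)=\int_{T_xM}\kappa(x,v)e^{i\langle v,\eta\rangle}dv,\qquad Fw(x)=\int_{T_xM}\kappa(x,v)\,w\big(\exp_x(v/t)\big)\,dv .$$
The function $f$ is real. Its restriction to $SM$ is smooth and compactly supported, and we call such restrictions {\it admissible}. Admissible functions are dense in $C_0(SM)$. Indeed, one can extend a real element of $C_c^\infty(SM)$ to $C_c^\infty(TM)$, invert the Fourier transform in the fibers, and cut off at large $|v|$.

The operator $F$ is a semiclassical pseudodifferential operator with parameter $1/t$. Its kernel has compact support, its symbol decays rapidly in the fibers, and its principal symbol is $f$. By the symbol calculus \cite[Chapters 4 and 14]{Zw} there is a constant $C_0$ such that
\begin{equation}\label{Fbound}
\norm{F}\le C_0,\qquad\norm{F-F^*}\le C_0/t .
\end{equation}
Also $\langle Fu_j,u_j\rangle\to\int f\,d\mu$ if $(t_j,u_j)$ has quantum limit $\mu$ and $t=t_j$.

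The same formula defines $F$ on functions on $X$. For $w\in C_c^\infty(X)$ put
$$\Pi w=\sum_{\gamma\in\Gamma}w\circ\gamma\in C_c^\infty(M).$$
The map $\Pi$ commutes with $\Delta$ and with $F$. We fix $\chi\in C_c^\infty(X)$ such that $\Pi\chi=1$ on the projection of the support of $\kappa$ to $M$. We also fix a ball $B\subset X$, with center $o$ and radius $R$, that contains the $1$-neighborhood of the support of $\chi$. For large $t$ and continuous $w$ on $M$ we then have
\begin{equation}\label{local}
\norm{Fw}\le C\sup_B|w| .
\end{equation}

\subsection{The perturbed evolution}
For $z\in\mathbb C$ and $s\ge0$ put
$$H=\frac{1}{2t}\big(\Delta-\rho^2-t^2\big),\qquad U_z(s)=\exp\big(s(-iH+zF)\big).$$
These operators act on $L^2(M)$. Since $H$ is self-adjoint and $F$ is bounded, $U_0(s)$ is unitary and $U_z(s)$ is an entire function of $z$. Differentiating $\norm{U_z(s)w}^2$ and using \eqref{Fbound} gives
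\begin{equation}\label{energy}
\norm{U_z(s)}\le\exp\Big(C_0s\big(|\re z|+|\im z|/t\big)\Big).
\end{equation}
Finally, $\mathcal E_t\subset L^2(M)$ denotes the spectral subspace of $\Delta-\rho^2$ for the interval $[(t-1)^2,(t+1)^2]$. It is preserved by $U_0(s)$.

\section{Growth of the perturbed evolution on compact sets}
In this section we fix an admissible $f$ with its operator $F$, and positive numbers $\epsilon$, $K$, $Y$. We always assume that $t$ is large and that
\begin{equation}\label{range}
\re z=1,\qquad|\im z|\le Y,\qquad 0\le s\le K\log t .
\end{equation}
Constants may depend on the fixed data, but not on $t$, $z$, $s$ or $\xi$.

\subsection{Evolution of a plane wave}
Fix $\xi\in\partial X$ and write $b=b_\xi$ and $\omega=e_{t,\xi}$. We first compute how $H$ and $F$ act on a product $\omega a$ with $a\in C^\infty(X)$. The product rule gives
\begin{equation}\label{conjH}
\omega^{-1}(-iH)(\omega a)=-Va-\frac{i}{2t}(\Delta+2\rho V)a .
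\end{equation}
Next put $\hbar=1/t$ and $\beta(\hbar,x,v)=\hbar^{-1}\big(b(\exp_x\hbar v)-b(x)\big)$. Then
\begin{equation}\label{conjF}
\omega^{-1}F(\omega a)(x)=\int_{T_xX}\kappa(x,v)\,e^{(i-\rho\hbar)\beta(\hbar,x,v)}\,a(\exp_x\hbar v)\,dv .
\end{equation}
The function $\beta$ is smooth up to $\hbar=0$, where it equals $\langle v,V(x)\rangle$. It is invariant under $NA$, so its derivatives are bounded for bounded $|v|$ and $\hbar$. The derivatives of the lift of $\kappa$ are bounded as well. Thus the operator \eqref{conjF} is bounded on each $C^k$, uniformly in $t$.

Put $f_\xi(x)=f(x,V(x))$. Taylor's formula in $\hbar$ gives, for every $J\ge2$,
\begin{equation}\label{taylor}
\omega^{-1}(-iH+zF)(\omega a)=(-V+zf_\xi)a+\sum_{l=1}^{J-1}t^{-l}D_la+t^{-J}R_Ja .
\end{equation}
Here each $D_l$ is a differential operator, independent of $t$, whose coefficients are bounded together with all their derivatives. The remainder satisfies $\sup|R_Ja|\le C_J\norm{a}_{C^J}$, and it is supported within distance $1$ of the support of $a$.

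\begin{lem}\label{wave}
There exist $C$ and $N$ such that, for every $\xi\in\partial X$ and every $a\in C_c^\infty(B)$,
$$\norm{F\,U_z(s)\,\Pi(e_{t,\xi}\,a)}\le C(1+s)^Ne^{(Q(f)+\epsilon)s}\norm{a}_{C^N}.$$
\end{lem}

\textbf{Proof.} We construct an approximate solution on $X$ to an order $J$ that will be chosen below. Put
$$\Phi(s,x)=\int_0^sf_\xi(\psi_{-\tau}x)\,d\tau=\int_{\psi_{-s}x}^{x}f .$$
Then $(\partial_s+V)\Phi=f_\xi$ and $\Phi(0,\cdot)=0$. By \eqref{contract}, $\norm{\Phi(s,\cdot)}_{C^k}\le C_ks$. Hence the coefficients of the differential operators $e^{-z\Phi}D_le^{z\Phi}$ grow at most polynomially in $s$, in every $C^k$ norm.

Define $q_0(s,\cdot)=a\circ\psi_{-s}$. For $1\le j<J$ define $q_j$ by
$$(\partial_s+V)q_j=\sum_{l=1}^je^{-z\Phi}D_l\big(e^{z\Phi}q_{j-l}\big),\qquad q_j(0,\cdot)=0 .$$
The solution of $(\partial_s+V)q=g$ with $q(0,\cdot)=0$ is $\int_0^sg(\tau,\psi_{\tau-s}\,\cdot)\,d\tau$. By induction on $j$ and \eqref{contract}, the function $q_j(s,\cdot)$ is supported in $\psi_s(B)$, and
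\begin{equation}\label{qbound}
\norm{q_j(s,\cdot)}_{C^k}\le C(1+s)^N\norm{a}_{C^N}
\end{equation}
with $C$ and $N$ depending on $j$ and $k$. Set
$$w(s)=\omega\,e^{z\Phi}\sum_{j=0}^{J-1}t^{-j}q_j,\qquad\text{so that}\quad w(0)=\omega a .$$

\underline{The error term.} Let $r(s)=(\partial_s+iH-zF)w(s)$. By \eqref{taylor} and the choice of the $q_j$, all terms of order $t^{-j}$ with $j<J$ cancel. The function $r(s)$ is supported within distance $1$ of $\psi_s(B)$, where $|\omega|$ is bounded. So, with $C$ and $N$ depending on $J$,
$$\sup|r(s)|\le C\,t^{-J}(1+s)^Ne^{s\sup_{SM}|f|}\norm{a}_{C^N}.$$
The support lies in the ball of radius $s+R+1$ about $o$. The number of points of any $\Gamma$-orbit in this ball is at most
$$\#\{\gamma\in\Gamma:d(o,\gamma o)\le2(s+R+1)\}\le Ce^{4\rho s}.$$
This bound also holds for orbits of points deep in a cusp. Since $M$ has finite volume, $\norm{\Pi r(s)}\le Ce^{4\rho s}\sup|r(s)|$. Duhamel's formula and \eqref{energy} now give
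$$\norm{\Pi w(s)-U_z(s)\Pi(\omega a)}\le\int_0^s\norm{U_z(s-\tau)\Pi r(\tau)}\,d\tau\le C\,t^{-J}e^{C_1s}\norm{a}_{C^N}.$$
Here $C_1$ does not depend on $J$, because powers of $1+s$ can be absorbed in $Ce^s$. We choose $J\ge\max\{2,C_1K\}$. By \eqref{range}, the right hand side is then at most $C\norm{a}_{C^N}$.

\underline{The main term.} By \eqref{local} it remains to bound $\Pi w(s)$ at a point $x\in B$. Suppose that $w(s)(\gamma x)\ne0$. Then $x'=\psi_{-s}(\gamma x)$ lies in $B$. It follows that $|d(o,\gamma o)-s|\le2R$ and that $|\omega(\gamma x)|\le Ce^{-\rho s}$. By Proposition \ref{PPS}(i),
$$\Phi(s,\gamma x)=\int_{x'}^{\gamma x}f\le\int_o^{\gamma o}f+C .$$
Using $\re z=1$, then \eqref{qbound} and Proposition \ref{PPS}(ii), we obtain
\begin{align*}
|\Pi w(s)(x)|&\le C(1+s)^N\norm{a}_{C^N}\,e^{-\rho s}\sum_{|d(o,\gamma o)-s|\le2R}\exp\int_o^{\gamma o}f\\
&\le C(1+s)^N\norm{a}_{C^N}\,e^{(P(f)-\rho+\epsilon)s}.
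\end{align*}
Since $Q(f)\ge P(f)-\rho$ and $Q(f)\ge0$, both terms satisfy the required bound. $\Box$

\subsection{Superposition of plane waves}
In the next lemma it is important that the power of $t$ does not depend on $N$.

\begin{lem}\label{decomp}
Let $u\in\mathcal E_t$ have norm one. There are functions $a_\xi\in C_c^\infty(B)$, depending continuously on $\xi\in\partial X$, such that
$$Fu=\int_{\partial X}\Pi(e_{t,\xi}\,a_\xi)\,d\xi\qquad\text{and}\qquad\norm{a_\xi}_{C^N}\le C_N\,t^{n-1}\quad\text{for all }N .$$
The constants $C_N$ do not depend on $u$.
\end{lem}

\textbf{Proof.} Fix an even Schwartz function $m_0\ge0$ such that $m_0\ge1$ on $[-1,1]$ and its Fourier transform is supported in $[-1,1]$. Put $m(\lambda)=m_0(\lambda-t)+m_0(\lambda+t)$. Then $u=m(\sqrt{\Delta-\rho^2})u'$ for some $u'\in\mathcal E_t$ with $\norm{u'}\le1$.

Let $B'$ be the $1$-neighborhood of $B$. The function
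$$g(\lambda,\xi)=\int_{B'}u'\,\overline{e_{\lambda,\xi}}$$
is bounded by a constant. By \eqref{kernel}, on $B$ we have $u=\int e_{t,\xi}\,c_\xi\,d\xi$, where
$$c_\xi=\int_0^\infty m(\lambda)\,e^{i(\lambda-t)b_\xi}\,g(\lambda,\xi)\,p(\lambda)\,d\lambda .$$
Differentiation under the integral gives
$$\norm{c_\xi}_{C^N}\le C_N\int_0^\infty m(\lambda)\,(1+|\lambda-t|)^N(1+\lambda)^{n-1}d\lambda\le C_N'\,t^{n-1}.$$
Now $Fu=\Pi(\chi Fu)$, and $\chi Fu$ only involves the values of $u$ on $B$. So we may take $a_\xi=\chi\,e_{t,\xi}^{-1}F(e_{t,\xi}c_\xi)$. The bound follows because \eqref{conjF} is uniformly bounded on $C^N$. $\Box$

We apply Lemma \ref{wave} to each $a_\xi$ and integrate over $\xi$. In the range \eqref{range}, any fixed multiple of $(1+s)^N$ is less than $t$ when $t$ is large. This proves:

\begin{cor}\label{growth}
For all large $t$, all $z$ and $s$ as in \eqref{range}, and all $u\in\mathcal E_t$ of norm one,
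$$\norm{F\,U_z(s)\,Fu}\le t^{n}\,e^{(Q(f)+\epsilon)s}.$$
\end{cor}

\section{Proof of Theorem \ref{pressure}}
We first bound the time averages of $F$ for an arbitrary state in $\mathcal E_t$.

\begin{prop}\label{average}
Let $f$ be admissible, let $\epsilon,K>0$, and put $T=K\log t$. If $t$ is large, then for every $u\in\mathcal E_t$ of norm one the functions $u_s=U_0(s)u$ satisfy
$$\frac1T\int_0^T\re\langle Fu_s,u_s\rangle\,ds\le Q(f)+3\epsilon+\frac{n+1}{K}.$$
\end{prop}

\textbf{Proof.} Write $Q=Q(f)$ and put
$$\phi(z)=\langle U_z(T)u,u_T\rangle,\qquad I=\int_0^T\langle Fu_s,u_s\rangle\,ds .$$
We use Duhamel's formula in its two forms,
\begin{align*}
U_z(T)&=U_0(T)+z\int_0^TU_0(T-s)\,F\,U_z(s)\,ds,\\
U_z(s)&=U_0(s)+z\int_0^sU_z(s-\tau)\,F\,U_0(\tau)\,d\tau .
\end{align*}
Inserting the second in the first gives
\begin{equation}\label{dyson}
\phi(z)=1+zI+z^2\int_0^T\!\!\int_0^s\langle F\,U_z(s-\tau)\,Fu_\tau,\,u_s\rangle\,d\tau\,ds .
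\end{equation}

Choose $Y$ such that $\epsilon(Y^2-1)\ge C_0$. Put
$$L=(Q+2\epsilon)T+(n+1)\log t,\qquad \Psi(z)=\phi(z)\exp(\epsilon Tz^2-Lz).$$
We bound the entire function $\Psi$ on the boundary of the rectangle $0\le\re z\le1$, $|\im z|\le Y$.

\underline{(i)} If $\re z=0$, the exponential factor has modulus at most one. By \eqref{energy}, $|\Psi(z)|\le e^{C_0YT/t}$.

\underline{(ii)} If $|\im z|=Y$, the exponential factor has modulus at most $e^{\epsilon T(1-Y^2)}\le e^{-C_0T}$, because $L\ge0$. By \eqref{energy} we again have $|\Psi(z)|\le e^{C_0YT/t}$.

\underline{(iii)} If $\re z=1$, we apply Corollary \ref{growth} to $u_\tau\in\mathcal E_t$ in \eqref{dyson}. For large $t$,
$$|\phi(z)|\le1+CT+CT^2\,t^ne^{(Q+\epsilon)T}\le t^{n+1}e^{(Q+\epsilon)T}.$$
The exponential factor has modulus at most $e^{\epsilon T-L}$. So $|\Psi(z)|\le1$.

By the maximum principle, $|\Psi|\le e^{C_0YT/t}$ on the whole rectangle. At the point $z=T^{-2}$ this yields
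\begin{equation}\label{upper}
\log|\phi(T^{-2})|\le LT^{-2}+C_0YT/t .
\end{equation}
On the other hand $|I|\le C_0T$. By \eqref{Fbound} and \eqref{energy}, the last term of \eqref{dyson} is $O(T^{-2})$ at $z=T^{-2}$. Therefore
\begin{equation}\label{lower}
\log|\phi(T^{-2})|=T^{-2}\re I+O(T^{-2}).
\end{equation}
Since $T^3/t\to0$, comparing \eqref{upper} with \eqref{lower} gives $\re I\le L+O(1)$. Dividing by $T$ proves the proposition. $\Box$

Now let $(t_j,u_j)$ be a sequence of quasimodes with quantum limit $\mu$. We take $t=t_j$ in the definitions of $H$, $F$ and $U_z$. Then $\norm{Hu_j}=o(1/\log t_j)$.

On the orthogonal complement of $\mathcal E_t$ we have $|H|\ge\frac12$. So the component of $u_j$ in this complement tends to zero in norm. We replace $u_j$ by its normalized projection to $\mathcal E_{t_j}$. This is again a sequence of quasimodes, with the same quantum limit.

Let $f$ be admissible and fix $\epsilon$ and $K$. For $0\le s\le K\log t_j$,
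$$\norm{U_0(s)u_j-u_j}\le K\log t_j\,\norm{Hu_j}\longrightarrow0 .$$
Hence the average in Proposition \ref{average} equals $\re\langle Fu_j,u_j\rangle+o(1)$, which tends to $\int f\,d\mu$. Thus
$$\int f\,d\mu\le Q(f)+3\epsilon+\frac{n+1}{K}.$$
We let $\epsilon\to0$ and $K\to\infty$. This proves the theorem for admissible $f$. Both $\int f\,d\mu$ and $Q(f)$ are $1$-Lipschitz in $f$ for the supremum norm, so the inequality extends to $C_0(SM)$ by density. $\Box$

\section{Proof of Theorem \ref{main}}
Let $\mathcal M$ be the set of invariant measures on $SM$ of mass at most one. It is a convex, compact and metrizable subset of the dual of $C_0(SM)$, with the weak-$*$ topology. On $\mathcal M$ consider the affine function
$$\mathcal H(\nu)=h(\nu)-\rho\,|\nu| .$$
We have to show that $\mathcal H(\mu)\ge0$ for every quantum limit $\mu$.

\begin{lem}\label{usc}
The function $\mathcal H$ is upper semicontinuous on $\mathcal M$.
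\end{lem}

\textbf{Proof.} Let $\nu_j\to\nu$. After passing to a subsequence that realizes $\limsup\mathcal H(\nu_j)$, we may assume that $|\nu_j|\to c$. If $c=0$, then $\nu=0$ and $|\mathcal H(\nu_j)|\le\rho|\nu_j|\to0$. If $c>0$, the probability measures $\nu_j/|\nu_j|$ converge to $\nu/c$. Proposition \ref{EKP} gives
$$\limsup_j h(\nu_j)\le h(\nu)+\rho\,(c-|\nu|).$$
Subtracting $\rho c$ from both sides gives $\limsup\mathcal H(\nu_j)\le\mathcal H(\nu)$. $\Box$

Suppose that $\mu$ is a quantum limit with $\mathcal H(\mu)<0$. By Lemma \ref{usc}, the set
$$\mathcal C=\{(\nu,a)\in\mathcal M\times\mathbb R:\ a\le\mathcal H(\nu)\}$$
is closed and convex, and it does not contain $(\mu,0)$. By the Hahn--Banach theorem there exist $f\in C_0(SM)$, $c\in\mathbb R$ and $\delta>0$ such that
$$\int f\,d\nu+ca\le\int f\,d\mu-\delta\qquad\text{for all }(\nu,a)\in\mathcal C .$$
The choice $(\nu,a)=(\mu,\mathcal H(\mu))$ shows that $c>0$. After rescaling $f$ and $\delta$ we may assume that $c=1$.

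Taking $(\nu,a)=(0,0)$ gives $0\le\int f\,d\mu-\delta$. Taking the supremum over invariant probability measures $\nu$, with $a=\mathcal H(\nu)$, gives $P(f)-\rho\le\int f\,d\mu-\delta$. Together these say that $Q(f)<\int f\,d\mu$, which contradicts Theorem \ref{pressure}. $\Box$

\begin{rem}
The arguments of \S3 and \S4 do not use the shape of the ends of $M$. The geometry of the cusps enters only through Proposition \ref{EKP}.
\end{rem}

\begin{thebibliography}{E-L-M-V}

\bibitem[A1]{A1} Anantharaman, N.; Entropy and the localization of eigenfunctions. Ann. of Math. (2) 168 (2008), 435--475.

\bibitem[A2]{A2} Anantharaman, N.; Spectral deviations for the damped wave equation. Geom. Funct. Anal. 20 (2010), 593--626.

\bibitem[A-N]{A-N} Anantharaman, N.; Nonnenmacher, S.; Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold. Ann. Inst. Fourier 57 (2007), 2465--2523.

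\bibitem[A-S]{A-S} Anantharaman, N.; Silberman, L.; A Haar component for quantum limits on locally symmetric spaces. Israel J. Math. 195 (2013), 393--447.

\bibitem[Be]{Be} B\'erard, P.; On the wave equation on a compact Riemannian manifold without conjugate points. Math. Z. 155 (1977), 249--276.

\bibitem[D-J]{D-J} Dyatlov, S.; Jin, L.; Semiclassical measures on hyperbolic surfaces have full support. Acta Math. 220 (2018), 297--339.

\bibitem[E-K-P]{E-K-P} Einsiedler, M.; Kadyrov, S.; Pohl, A.; Escape of mass and entropy for diagonal flows in real rank one situations. Israel J. Math. 210 (2015), 245--295.

\bibitem[E-L-M-V]{E-L-M-V} Einsiedler, M.; Lindenstrauss, E.; Michel, Ph.; Venkatesh, A.; The distribution of closed geodesics on the modular surface, and Duke's theorem. Enseign. Math. (2) 58 (2012), 249--313.

\bibitem[He1]{He1} Helgason, S.; Groups and Geometric Analysis. Math. Surveys Monogr. 83, Amer. Math. Soc., 2000.

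\bibitem[He2]{He2} Helgason, S.; Geometric Analysis on Symmetric Spaces, second edition. Math. Surveys Monogr. 39, Amer. Math. Soc., 2008.

\bibitem[Hi]{Hi} Hirschman, I. I.; A note on entropy. Amer. J. Math. 79 (1957), 152--156.

\bibitem[I]{I} Iwaniec, H.; Spectral Methods of Automorphic Forms, second edition. Grad. Stud. Math. 53, Amer. Math. Soc., 2002.

\bibitem[L]{L} Lindenstrauss, E.; Invariant measures and arithmetic quantum unique ergodicity. Ann. of Math. (2) 163 (2006), 165--219.

\bibitem[M-U]{M-U} Maassen, H.; Uffink, J. B. M.; Generalized entropic uncertainty relations. Phys. Rev. Lett. 60 (1988), 1103--1106.

\bibitem[N-Z]{N-Z} Nonnenmacher, S.; Zworski, M.; Quantum decay rates in chaotic scattering. Acta Math. 203 (2009), 149--233.

\bibitem[P-P-S]{P-P-S} Paulin, F.; Pollicott, M.; Schapira, B.; Equilibrium states in negative curvature. Ast\'erisque 373 (2015).

\bibitem[P-S]{P-S} Phillips, R. S.; Sarnak, P.; On cusp forms for co-finite subgroups of $PSL(2,\mathbb R)$. Invent. Math. 80 (1985), 339--364.

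\bibitem[R]{R} Rivi\`ere, G.; Entropy of semiclassical measures in dimension 2. Duke Math. J. 155 (2010), 271--335.

\bibitem[R-S]{R-S} Rudnick, Z.; Sarnak, P.; The behaviour of eigenstates of arithmetic hyperbolic manifolds. Comm. Math. Phys. 161 (1994), 195--213.

\bibitem[Sc]{Sc} Schenck, E.; Energy decay for the damped wave equation under a pressure condition. Comm. Math. Phys. 300 (2010), 375--410.

\bibitem[So]{So} Soundararajan, K.; Quantum unique ergodicity for $SL_2(\mathbb Z)\backslash\mathbb H$. Ann. of Math. (2) 172 (2010), 1529--1538.

\bibitem[Ze]{Ze} Zelditch, S.; Mean Lindel\"of hypothesis and equidistribution of cusp forms and Eisenstein series. J. Funct. Anal. 97 (1991), 1--49.

\bibitem[Zw]{Zw} Zworski, M.; Semiclassical Analysis. Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
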